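\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{a4wide}
\usepackage{amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\cores}{cor}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\GSpin}{GSpin}
\DeclareMathOperator{\GW}{GW}

\title[The Hasse principle for classical groups]
{The Hasse principle for classical groups over $p$-adic curves, including $p=2$}
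\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Hasse principle conjectured by Colliot-Th\'el\`ene, Parimala and Suresh for all simply connected groups of classical type over the function field of a $p$-adic curve. There is no condition on $p$, so that dyadic fields and wildly ramified groups are included.
\end{abstract}

\maketitle

\section{Introduction}

Fix a $p$-adic field $K$ and a smooth, projective, geometrically connected curve $C$ over $K$, with function field $F$. For a discrete valuation $v$ of $F$ we write $F_v$ for the completion. Kato proved \cite[Prop.~5.2]{Ka86} that the map
\begin{equation}\label{kato}
H^3(F,\Q/\Z(2))\longrightarrow\prod_v H^3(F_v,\Q/\Z(2))
\end{equation}
is injective. Colliot-Th\'el\`ene, Parimala and Suresh \cite{CTPS} conjectured a non-abelian counterpart: a torsor under a semisimple simply connected group over $F$ should have a rational point as soon as it has a point over every $F_v$.

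We say that such a group is of \emph{classical type} if its factors are of type $A$, $B$, $C$ or $D$, trialitarian forms of $D_4$ being excluded. For these groups the conjecture is known when $p$ is a good prime. Hu \cite{Hu14} and Preeti \cite{Pr} treated the types $B$, $C$, $D$ for $p\neq2$. Parimala, Preeti and Suresh \cite{PPS} treated $\SL_1(A)$ when $p$ does not divide the index of $A$, and Parimala and Suresh \cite{PS} treated $\SU(A,\tau)$ when $p$ does not divide twice the index. At bad primes, the known cases are special families in which the Rost invariant has trivial kernel, so that \eqref{kato} applies. Examples are quasi-split groups and groups attached to certain algebras of square-free index, see \cite{CTPS,Hu14}. The prime $2$ is bad for every group of outer type $A$ and of type $B$, $C$ or $D$. We remove all conditions on $p$.

\begin{thm}\label{main}
Let $p$ be any prime, and let $G$ be a semisimple simply connected group of classical type over $F$. A $G$-torsor which has a point over $F_v$ for every discrete valuation $v$ of $F$ has a point over $F$.
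\end{thm}

Applied to the fibers of the spinor norm, the theorem gives the following.

\begin{cor}\label{spinor}
Let $A$ be a central simple $F$-algebra of degree at least $3$ with an orthogonal involution. An element of $F^\times$ which is a spinor norm over every $F_v$ is a spinor norm over $F$.
\end{cor}

The proofs at good primes use a regular model of $C$ on which the ramification of $G$ is tame and has normal crossings. We work instead on the Berkovich curve $C^{\mathrm{an}}$, where patching is available by the work of Mehmeti \cite{Meh}. The price is that non-discrete valuations have to be understood. The essential ones are the points of type $3$, whose value group is a dense copy of $\Z^2$ in $\mathbb R$. Our main local result concerns these points.

\begin{thm}\label{local}
Let $M$ be the completion of $F$ at a point of type $3$.

a) Every class $\alpha\in\Br(M)$ has index equal to its period, and if $\alpha\neq0$ then $\alpha\cup\lambda\neq0$ in $H^3(M,\Q/\Z(2))$ for some $\lambda\in M^\times$.

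b) Let $G$ be an absolutely almost simple, simply connected group of classical type over $M$. Then the Rost invariant of $G$ has trivial kernel on $H^1(M,G)$, and the group $G(M)/R$ of $R$-equivalence classes is trivial.
\end{thm}

Part a) is an analogue of Kato's theory of the Brauer group of a two-dimensional local field \cite{Ka79}. For wild algebras over the completions at points of type $2$, see \cite{Hu19}. We use the unit filtration on Milnor $K$-theory as in \cite{BK}, the new difficulty being that it is indexed by a dense set. Part b) is deduced from a). The argument adapts Wang's proof \cite{Wa} of the vanishing of $SK_1$, and the induction used by Bayer-Fluckiger and Parimala \cite{BP} in cohomological dimension two.

Section \ref{secpatch} contains a patching theorem for groups which need not be rational. The two parts of Theorem \ref{local} are proved in Sections \ref{seccoh} and \ref{secgroups}, and Theorem \ref{main} in Section \ref{sechasse}. We do not prove the conjecture for exceptional groups, and Section \ref{secexc} says what is missing.

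\section{Patching on the analytic curve}\label{secpatch}

This section establishes a local-global principle with respect to all points of $X=C^{\mathrm{an}}$. For rational groups it is due to Mehmeti \cite{Meh}, following Harbater, Hartmann and Krashen \cite{HHK}. The role of $R$-equivalence in the obstruction to patching appears in \cite{CHHKPS}.

\subsection{Points and completions}\label{points}

Each point $x\in X$ defines a real valuation of $F$, with completion $F_x$. If $x$ is rigid, that is, a closed point of $C$, we take the order of vanishing at $x$. Otherwise we take the valuation defining $x$, normalized by $v(p)=1$. There are three possibilities.
\begin{itemize}
\item The point is rigid, or its residue field is transcendental over $\mathbb F_p$ (type $2$). The valuation is then discrete.
\item The value group is not contained in $\Q$ (type $3$).
\item The value group lies in $\Q$ and the residue field is algebraic over $\mathbb F_p$. We call these points \emph{small}. They are the non-rigid points of types $1$ and $4$.
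\end{itemize}

Let $\cM$ be the sheaf of meromorphic functions on $X$. The stalk $\cM_x$ is a henselian valued field with completion $F_x$ \cite[Thms.~2.1.5, 2.3.3]{Be}. Hence a scheme of finite type over $\cM_x$ with an $F_x$-point has an $\cM_x$-point. Indeed, in characteristic zero the point factors through a smooth subscheme, to which Hensel's lemma applies.

\subsection{Nice covers}

By \cite[\S2]{Meh}, every open cover of $X$ is refined by a \emph{nice cover}: a finite cover by connected affinoid domains, none contained in another, any two of which meet in a finite set of points of type $3$. We call these intersection points \emph{crossings}. A point of type $3$ has two branches, so a crossing $y$ lies on exactly two members. For a nice cover $(V_j)$ we denote them by $V_{j(y)}$ and $V_{j'(y)}$, in some order. Every $V_j$ contains a crossing $y$, and the field $\cM(V_j)$ embeds in $F_y$.

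Meromorphic functions on the $V_j$ which agree at the crossings come from an element of $F$. Indeed, they have finitely many poles, all rigid, so they glue to a section of $\cO(D)$ for some divisor $D$ on $C$, and GAGA applies.

\begin{lem}\label{factor}
Let $G$ be a connected reductive group over $F$, and let $(V_j)$ be a nice cover. Every family $(g_y)\in\prod_yG(F_y)$, indexed by the crossings and sufficiently close to $1$, has the form $g_y=h_{j(y)}^{-1}h_{j'(y)}$ with $h_j\in G(\cM(V_j))$.
\end{lem}

\begin{proof}
The group $G$ is unirational, and a dominant map in characteristic zero is generically smooth. After a translation and a restriction to a linear subspace, we obtain a rational map $\Phi:\A^m\dashrightarrow G$ over $F$ which is \'etale at $0$ and sends $0$ to $1$. Over $F_y$ it is an analytic isomorphism near $0$, and
$$\Phi(\xi)^{-1}\Phi(\eta)=\Phi\bigl(\eta-\xi+Q_y(\xi,\eta)\bigr)$$
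for a convergent power series $Q_y$ without terms of degree less than $2$.

Choose an effective divisor $D$ with $H^1(C,\cO(D))=0$. By GAGA and Tate's acyclicity theorem, the \v Cech differential
$$d:\prod_j\Gamma(V_j,\cO(D))^m\longrightarrow\prod_yF_y^m$$
is a continuous surjection of $K$-Banach spaces. By the open mapping theorem it has a set-theoretic section $\sigma$ with $\|\sigma(z)\|\le c\|z\|$ for some constant $c$. Let $Q$ be the map between the same spaces defined near $0$ by the $Q_y$. On a small ball it has Lipschitz constant at most $1/(2c)$. For small $z$ the sequence
$$\xi^{(0)}=0,\qquad \xi^{(k+1)}=\xi^{(k)}+\sigma\bigl(z-d\xi^{(k)}-Q(\xi^{(k)})\bigr)$$
stays in this ball, and the error is at least halved at each step. The limit $\xi=(\xi_j)$ satisfies $d\xi+Q(\xi)=z$. Take $z=(\Phi^{-1}(g_y))$ and $h_j=\Phi(\xi_j)$. The point $\xi_j$ lies in the domain of $\Phi$, as can be checked at a crossing.
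\end{proof}

\subsection{The patching theorem}

\begin{thm}\label{patch}
Let $G$ be a connected reductive group over $F$ such that $G(F_x)/R=1$ for all points $x$ of type $3$. A $G$-torsor $Z$ with $Z(F_x)\neq\emptyset$ for all $x\in X$ has an $F$-point.
\end{thm}

\begin{proof}
The torsor has a meromorphic section near every point. Hence there is a nice cover $(U_i)$, and for each $i$ a meromorphic section $a_i$ of $Z$ on a neighborhood of $U_i$. Let $S$ be the set of crossings. For $x\in S$ write $a_{i(x)}=g_xa_{i'(x)}$ with $g_x\in G(\cM_x)$.

In a group, a chain of rational curves can be multiplied into a single one. So there is a rational map $\varphi_x:\A^1\dashrightarrow G$ over $F_x$ with $\varphi_x(0)=1$ and $\varphi_x(1)=g_x$. Such maps of bounded degree are parametrized by a scheme of finite type over $\cM_x$, so we may take $\varphi_x$ over $\cM_x$. Choose disjoint connected open neighborhoods $W_x$ of the points $x\in S$, such that $\varphi_x$, $a_{i(x)}$ and $a_{i'(x)}$ are defined over $\cM(W_x)$, and such that $W_x$ meets only $U_{i(x)}$ and $U_{i'(x)}$.

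The sets $W_x$ and $U_i\setminus S$ form an open cover of $X$. Let $(V_j)$ be a nice refinement, and label each $V_j$ by one of these sets containing it. For $f\in F$ outside a finite set, define $b_j\in Z(\cM(V_j))$ by
$$b_j=\begin{cases}a_i&\text{if $V_j$ has label $U_i\setminus S$,}\\
\varphi_x(f)\,a_{i'(x)}&\text{if $V_j$ has label $W_x$.}\end{cases}$$
Let $y$ be a crossing of $(V_j)$. If the two labels at $y$ agree, so do the two sections. Otherwise the labels are $W_x$ and $U_i\setminus S$, with $i=i(x)$ or $i=i'(x)$. The sections then differ by $\varphi_x(f)\varphi_x(1)^{-1}$ in the first case, and by $\varphi_x(f)$ in the second. By weak approximation we can choose $f$ close to $1$ at the crossings of the first kind, and close to $0$ at those of the second kind. All transition elements are then close to $1$. By Lemma \ref{factor} there are $h_j\in G(\cM(V_j))$ such that the sections $h_jb_j$ agree at all crossings. Since $Z$ is affine, they come from a point of $Z(F)$.
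\end{proof}

\section{Galois cohomology of the completions}\label{seccoh}

We now study the fields $F_x$ at the small points and at the points of type $3$.

\subsection{Notation}

All fields have characteristic zero, residue fields excepted. We write $H^3(M)=H^3(M,\Q/\Z(2))$. We use the norm residue theorem \cite{MS,Vo} freely. It identifies $K_q^{\mathrm{Mil}}(M)/n$ with $H^q(M,\mu_n^{\otimes q})$, and implies that $H^{q+1}(M,\mu_n^{\otimes q})$ is the $n$-torsion of $H^{q+1}(M,\Q/\Z(q))$.

For $\alpha\in\Br(M)$, let $\Nrd(\alpha)\subset M^\times$ be the group of reduced norms of any algebra in the class $\alpha$. It contains $N_{L/M}\Nrd(\alpha_L)$ for every finite extension $L/M$, and $\alpha\cup\Nrd(\alpha)=0$. Merkurjev and Suslin \cite[Thm.~12.2]{MS} proved the following converse:
\begin{equation}\label{ms}
\text{if $\alpha$ has prime index and $\alpha\cup\lambda=0$, then $\lambda\in\Nrd(\alpha)$.}
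\end{equation}

\begin{defn}
A field $M$ is a \emph{duality field} if $\cd M\le3$ and every finite extension $L$ of $M$ has the following properties.
\begin{itemize}
\item[(D1)] For every prime $\ell$, the $\ell$-torsion of $H^3(L)$ has order $\ell$.
\item[(D2)] Every class in $\Br(L)$ has index equal to its period.
\item[(D3)] If $\alpha\in\Br(L)$ is non-zero, then $\alpha\cup L^\times\neq0$.
\end{itemize}
\end{defn}

Corestriction is surjective in the top cohomological degree. So if $\cd M\le3$ and (D1) holds, it is bijective on the $\ell$-torsion of $H^3$. It follows that
\begin{equation}\label{corinj}
\cores:H^3(L')\longrightarrow H^3(L)\quad\text{is injective}
\end{equation}
for all finite extensions $L'/L/M$.

\subsection{Small points}

\begin{prop}\label{small}
If $x$ is small, then $\cd F_x\le2$.
\end{prop}

\begin{proof}
A finite extension of $F_x$ is the completion of a finite extension of $F$ at a small point. Moreover, every cohomology class of $F_x$ comes from a finite extension of $F$ inside $F_x$. As $K$ and $F$ are arbitrary, it suffices to show that $H^3(F,\Z/\ell)\to H^3(F_x,\Z/\ell)$ is zero when $\mu_\ell\subset K$.

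We have $\cd K=2$ and $\cd F\bar K=1$. The Hochschild--Serre spectral sequence gives
$$H^3(F,\Z/\ell)\simeq H^2\bigl(K,(F\bar K)^\times/\ell\bigr).$$
A given class comes from a finite submodule $V$. Choose $K'/K$ finite such that $V$ is generated by elements of $FK'$. The corestriction $H^2(K',V)\to H^2(K,V)$ is surjective. So our class is the corestriction of $\chi\cup\pi\cup f$, where $\chi$ is an unramified character of order $\ell$ of $K'$, $\pi$ is a uniformizer of $K'$, and $f\in(FK')^\times$.

It remains to see that $\chi\cup\pi\cup f$ vanishes over each completion $M$ of $FK'$ above $x$. The residue field of $M$ is algebraic over $\mathbb F_p$, so $\chi\cup u=0$ for every unit $u$. If $v(\pi)$ is divisible by $\ell$ in the value group, then $\chi\cup\pi=0$. If not, $M^\times/\ell$ is generated by $\pi$ and the units, because the value group lies in $\Q$. We conclude since $\chi\cup\pi\cup\pi=\chi\cup(-1)\cup\pi=0$.
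\end{proof}

\subsection{The unit filtration at a point of type 3}

Let $M=F_x$ with $x$ of type $3$. Choose $T\in F$ with $v(T)$ irrational. Then $M$ is finite over the completion $M_0$ of $K(T)$, which consists of the convergent Laurent series $\sum a_iT^i$ with $a_i\in K$. So $M$ has finite residue field and value group $\Gamma\simeq\Z^2$. By the generalized stability theorem \cite[Thm.~1.1]{Ku}, the extension $M/M_0$ has no defect. That is, it has a basis $(b_i)$ with $v(\sum c_ib_i)=\min v(c_ib_i)$ for all $c_i\in M_0$.

Choose $s,t\in M^\times$ whose valuations form a basis of $\Gamma$. Let $\Lambda$ be the group generated by $s$, $t$ and the roots of unity of order prime to $p$. For a real number $\gamma>0$ put $U^\gamma=\{u:v(u-1)\ge\gamma\}$, and let $U$ be the union of the $U^\gamma$. Then $M^\times=\Lambda\times U$ and $\Lambda/\Lambda^p=\Gamma/p\Gamma$.

\begin{lem}\label{expansion}
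Let $0<\gamma<c$. Modulo $U^c$, every element of $U^\gamma$ is a finite product of elements $1-g$ with $g\in\Lambda$ and $v(g)\ge\gamma$.
\end{lem}

\begin{proof}
Let $\Lambda'$ be generated by $\Lambda$, $T$, the $b_i$ and a uniformizer of $K$. Every $a\in M$ is a convergent sum of elements of $\Lambda'$ of valuation at least $v(a)$. We have $\Lambda'=\Lambda\times(\Lambda'\cap U)$. The second factor is finitely generated, hence contained in $U^\epsilon$ for some $\epsilon>0$. Thus $a=\sum g_i+a'$ with a finite sum, $g_i\in\Lambda$, $v(g_i)\ge v(a)$ and $v(a')\ge v(a)+\epsilon$. If $v(a)\ge\gamma$, then $(1-a)/\prod(1-g_i)$ lies in $U^{v(a)+\min(\epsilon,\gamma)}$. The lemma follows by iteration.
\end{proof}

Assume for the rest of this subsection that $\mu_p\subset M$, and put $e=p/(p-1)\in p\Gamma$. By Hensel's lemma, $U^\gamma$ consists of $p$-th powers if $\gamma>e$. The image of $U^e$ in $M^\times/p$ has order $p$. It is generated by an element $u_0=1-w$ with $v(w)=e$, whose $p$-th root generates the unramified extension of degree $p$.

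Put $k_q=K_q^{\mathrm{Mil}}(M)/p$, and let $U^\gamma k_q$ be generated by the symbols with an entry in $U^\gamma$. This group is zero for $\gamma>e$. Recall that $\{a,a\}=\{-1,a\}$. The element $-1$ is a $p$-th power if $p$ is odd, and lies in $U^1$ if $p=2$.

\begin{lem}\label{symbols}
a) If $v(a),v(b)>0$, then
$$\{1-a,1-b\}\equiv\{1-ab,-a\}\pmod{U^{v(ab)+\min(v(a),v(b))}k_2}.$$
In particular, $\{U^\gamma,U^{\gamma'}\}\subset U^{\gamma+\gamma'}k_2$.

b) If $g,h\in\Lambda$ form a basis of $\Lambda/\Lambda^p$, then
$$U^\gamma k_2=\{U^\gamma,g\}+\{U^\gamma,h\},\qquad U^\gamma k_3=\{U^\gamma,g,h\}.$$
\end{lem}

\begin{proof}
The elements $(1-a)/(1-ab)$ and $a(1-b)/(1-ab)$ have sum $1$. Expanding the Steinberg relation gives
$$\{1-a,1-b\}=\{1-ab,-a\}+\{1-a,1-ab\}+\{1-ab,1-b\}.$$
Apply this identity to the last two terms, and continue. Each step raises the sum of the two valuations by at least $\min(v(a),v(b))$, so that after finitely many steps the remaining terms vanish. This proves a).

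If $a,b\in\Lambda$, the same process writes $\{1-a,1-b\}$ as a sum of terms $\{1-c,-c'\}$ with $c,c'\in\Lambda$ and $v(c)\ge v(ab)$. By Lemma \ref{expansion} and a), we obtain $U^\gamma k_2=\{U^\gamma,\Lambda\}+U^{\gamma+1}k_2$. Iteration gives the first formula of b). Using it twice, we find
$$U^\gamma k_3=\{U^\gamma,\Lambda,\Lambda\}\subset\{U^\gamma,g,h\}+U^{\gamma+1}k_3,$$
and the second formula follows by iteration again.
\end{proof}

The next lemma takes the place of induction on a discrete filtration.

\begin{lem}\label{step}
For every $\gamma_0>0$ there is $0<\delta\le\min(1,\gamma_0)$ with the following property. Let $\gamma_0\le\gamma<e$ and $\gamma^+=\min(\gamma+\delta,e)$. Modulo $M^{\times p}U^{\gamma^+}$, every element of $U^\gamma$ is a finite product of elements $1-g$ with $g\in\Lambda\setminus\Lambda^p$ and $v(g)\ge\gamma$.
\end{lem}

\begin{proof}
Write $-p\in g_0U^\epsilon$ with $g_0\in\Lambda$ and $\epsilon>0$, and put $\delta=\min(1,\epsilon,\gamma_0/p)$. By Lemma \ref{expansion} it suffices to treat $1-g$ with $g=h^p$, $h\in\Lambda$ and $\gamma\le v(g)<e$. We have
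$$\frac{1-h^p}{(1-h)^p}\in1+ph\,U^{v(h)}.$$
Hence $1-g$ is congruent to $1-g'$ modulo $M^{\times p}U^{v(g')+\delta}$, where $g'=g_0h$. Moreover
$$e-v(g')=\frac{e-v(g)}p,$$
so that $v(g)<v(g')<e$. If $g'\in\Lambda^p$ we repeat the operation. It stops, because the non-zero element $e-v(g)$ of $\Gamma\simeq\Z^2$ is not infinitely $p$-divisible.
\end{proof}

\begin{lem}\label{leading}
The group $k_3$ is generated by $\{u_0,s,t\}$. For every non-zero $\beta\in k_2$ there are a basis $g,h\in\Lambda$ of $\Lambda/\Lambda^p$ and $\eta>0$ such that one of the following holds:
\begin{itemize}
\item[(i)] $\beta\in\{g,h\}+U^\eta k_2$;
\item[(ii)] $\beta\in\{1-g,h\}+U^{v(g)+\eta}k_2$, with $0<v(g)<e$;
\item[(iii)] $\beta=\{u_0,h\}$.
\end{itemize}
\end{lem}

\begin{proof}
A given element of $k_3$ lies in some $U^{\gamma_0}k_3$, since $\Lambda/\Lambda^p$ has dimension $2$. Let $g\in\Lambda\setminus\Lambda^p$ with $v(g)>0$, and complete it to a basis $g,h$. Then $\{1-g,s,t\}$ is a multiple of $\{1-g,h,h\}$, which lies in $U^{v(g)+1}k_3$. By Lemmas \ref{symbols} and \ref{step}, we get $U^\gamma k_3=U^{\gamma^+}k_3$ for $\gamma_0\le\gamma<e$. After finitely many steps our element lies in $U^ek_3=\{U^e,s,t\}$.

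Write $\beta\in c\{s,t\}+U^{\gamma_0}k_2$. If $p\nmid c$, we are in case (i). Suppose now that $\beta\in U^\gamma k_2$ with $\gamma_0\le\gamma<e$. Modulo $U^{\gamma^+}k_2$, it is a sum of symbols $\{1-g,s\}$ and $\{1-g,t\}$ with $g\in\Lambda\setminus\Lambda^p$ and $\gamma\le v(g)<\gamma^+$.

Consider the terms in which $g$ has a given valuation. The corresponding elements $g_i$ differ by roots of unity of order prime to $p$, so a single $h$ completes each of them to a basis. As $\{1-g_i,g_i\}=0$, these terms add up to $\{\prod(1-g_i)^{n_i},h\}$ for some integers $n_i$. The element $\sum n_ig_i/g_1$ is an integer of an unramified extension of $\Q_p$, hence congruent modulo $p$ to $0$ or to a root of unity in $\Lambda$. So modulo $U^{\gamma^+}$ the product is $1$, or is $1-g$ for some $g\in\Lambda$ of the given valuation.

Thus $\beta$ is congruent modulo $U^{\gamma^+}k_2$ to a sum of symbols $\{1-g,h\}$ as in (ii), with distinct valuations $v(g)<\gamma^+$. If the sum is not empty, the term of least valuation gives (ii). Otherwise we replace $\gamma$ by $\gamma^+$. If (ii) never occurs, we reach $\beta\in U^ek_2=\{u_0,\Lambda\}$, which is (iii).
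\end{proof}

\subsection{Duality}

The following result contains Theorem \ref{local}~a).

\begin{thm}\label{duality}
If $x$ is of type $3$, then $M=F_x$ is a duality field.
\end{thm}

\begin{proof}
We have $\cd M\le\cd F\le3$. Finite extensions of $M$ are fields of the same kind, so it suffices to check the three properties for $M$. Fix a prime $\ell$.

Let $\chi$ be an unramified character of order $\ell$. The class $\chi\cup s$ is non-zero since $v(s)\notin\ell\Gamma$. The reduced norms of the corresponding cyclic algebra have valuations in $\Z v(s)+\ell\Gamma$. By \eqref{ms} we obtain
\begin{equation}\label{nonzero}
\chi\cup s\cup t\neq0.
\end{equation}
It is now enough to prove the following statements when $\mu_\ell\subset M$.
\begin{itemize}
\item[(1)] The group $K^{\mathrm{Mil}}_3(M)/\ell$ is cyclic.
\item[(2)] Every non-zero $\beta\in K_2(M)/\ell$ has non-zero product with some element of $M^\times$.
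\item[(3)] Every such $\beta$ is a single symbol.
\end{itemize}
Indeed, $M(\mu_\ell)/M$ has degree prime to $\ell$. So (1) and \eqref{nonzero} give (D1), and hence \eqref{corinj}. Then (2) and the projection formula give (D3). By (3), classes of prime period have prime index, and (D2) follows by induction on the period.

Suppose that $\ell\neq p$. Then $M^\times/\ell$ has a basis $u,s,t$ with $u$ a unit, and symbols of two units vanish. So $\{u,s,t\}$ generates $K_3^{\mathrm{Mil}}(M)/\ell$. Write $\beta=a\{u,s\}+b\{u,t\}+c\{s,t\}$ with $a,b,c\in\Z/\ell$. If $c\neq0$, then $\beta=\{s^cu^b,tu^{-a/c}\}$, and its product with $u$ is non-zero. If $c=0$, then $\beta=\{u,s^at^b\}$, and its product with $s$ or with $t$ is non-zero.

Suppose that $\ell=p$. Statement (1) is part of Lemma \ref{leading}. By \eqref{nonzero} and $\{u_0,-1\}=0$, we have $\{u_0,g,h\}\neq0$ for every basis $g,h$ of $\Lambda/\Lambda^p$. In the three cases of Lemma \ref{leading}, multiply $\beta$ by $u_0$, by $1-w/g$ and by $g$ respectively. By Lemma \ref{symbols}~a), the product is $\pm\{u_0,g,h\}$. This proves (2).

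Statement (3) is clear in case (iii). Put $a_0=g$ and $\gamma=0$ in case (i). Put $a_0=1-g$ and $\gamma=v(g)$ in case (ii). We may assume $\eta\le1$, and also $\eta\le\gamma$ in case (ii). Suppose that we have found
$$a\in a_0U^{\gamma+\eta},\qquad b\in hU^\eta,\qquad\text{with}\qquad\beta-\{a,b\}\in U^{\gamma+\theta}k_2$$
for some $\theta\ge\eta$. For $\theta=\eta$ we can take $a=a_0$ and $b=h$. By Lemma \ref{symbols}~b),
$$\beta-\{a,b\}=\{y,h\}+\{1-z,g\},\qquad y,\ 1-z\in U^{\gamma+\theta}.$$
Define $y'\in U^\theta$ by $y'=(1-z)^{-1}$ in case (i), and by $y'=1-z/g$ in case (ii). Lemma \ref{symbols}~a) gives the following congruences modulo $U^{\gamma+\theta+\eta}k_2$:
$$\{ay,by'\}-\{a,b\}=\{y,b\}+\{ay,y'\}\equiv\{y,h\}+\{a_0,y'\}\equiv\{y,h\}+\{1-z,g\}.$$
So the pair $(ay,by')$ satisfies our conditions with $\theta+\eta$ in place of $\theta$. After finitely many steps $\gamma+\theta>e$, and $\beta$ is a symbol.
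\end{proof}

\section{Classical groups over duality fields}\label{secgroups}

Throughout this section $M$ is a duality field. We prove the following theorem type by type. Together with Theorem \ref{duality} it gives Theorem \ref{local}~b).

\begin{thm}\label{classical}
Let $G$ be an absolutely almost simple, simply connected group of classical type over $M$. Then the Rost invariant $r:H^1(M,G)\to H^3(M)$ has trivial kernel, and $G(M)/R=1$.
\end{thm}

We refer to \cite{KMRT} for the description of the classical groups and their torsors. The Rost invariant generates the group of those invariants of $G$-torsors with values in $H^3$ which vanish on the trivial torsor \cite[Part II, Thm.~9.11]{GMS}. So all such invariants vanish when $r$ does. For $\SL_1(A)$, the torsors are classified by $M^\times/\Nrd(A^\times)$, and $\lambda\mapsto[A]\cup\lambda$ is another generator.

For the powers of the fundamental ideal of the Witt ring there are isomorphisms $e_q:I^q/I^{q+1}\to H^q(-,\Z/2)$ \cite{OVV}. So $I^q=0$ over a field of cohomological dimension less than $q$. In particular, $e_3$ identifies $I^3(M)$ with $\Z/2$.

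\subsection{Inner type $A$}

Commutators in $A^\times$ are $R$-trivial in $\SL_1(A)$. Hence Theorem \ref{classical} for $\SL_1(A)$ follows from the next result.

\begin{prop}\label{inner}
Let $A$ be a central simple $M$-algebra with class $\alpha$ and index $n$.

a) The map $\alpha\cup-:M^\times\to H^3(M)$ has kernel $\Nrd(\alpha)$, and its image is cyclic of order $n$.

b) Every element of $A$ of reduced norm $1$ is a product of commutators.
\end{prop}

\begin{proof}
a) The image is killed by $n$, so it is cyclic by (D1). It has order $n$ by (D2) and (D3). Suppose that $\alpha\cup\lambda=0$, and let $\ell$ be a prime dividing $n$. The class $(n/\ell)\alpha$ has index $\ell$. By \eqref{ms} it has a splitting field $L$ of degree $\ell$ such that $\lambda=N_{L/M}(\mu)$ for some $\mu\in L^\times$. Then $\alpha_L\cup\mu=0$ by \eqref{corinj}, and $\alpha_L$ has smaller period than $\alpha$. By induction $\mu\in\Nrd(\alpha_L)$, so $\lambda\in\Nrd(\alpha)$.

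b) We may assume that $A$ is a division algebra and that $n$ is a power of a prime $\ell$. We argue by induction on $n$. Let $a\in A$ have reduced norm $1$. Extensions of degree prime to $\ell$ induce injections on $SK_1$. So we may assume that a maximal subfield containing $a$ contains a cyclic extension $L/M$ of degree $\ell$, with generator $\sigma$. The centralizer $A'$ of $L$ contains $a$. By Hilbert's Theorem 90, $\Nrd_{A'}(a)=\sigma(c)/c$ for some $c\in L^\times$.

By a), the group $\alpha_L\cup L^\times$ has order $n/\ell$. Its subgroup $\alpha_L\cup M^\times$ corestricts onto $\ell\alpha\cup M^\times$, which has the same order. Hence $L^\times=M^\times\Nrd(\alpha_L)$, and we may assume $c=\Nrd_{A'}(b)$ with $b\in A'$. Let $g\in A^\times$ induce $\sigma$ on $L$. Then $gbg^{-1}b^{-1}$ lies in $A'$, and has the same reduced norm in $A'$ as $a$. We conclude by the induction hypothesis for $A'$.
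\end{proof}

\subsection{Type $C$}

These groups are rational, so $G(M)/R=1$. By (D2), either $G$ is split and has no non-trivial torsors, or $G$ is the group of a hermitian form $h$ over a quaternion division algebra. In the second case a torsor is a form $h'$ of the same rank. It is determined by its trace form $q_{h'}$, and $q_{h'}-q_h\in I^3$. If the Rost invariant vanishes, so does the invariant $e_3(q_{h'}-q_h)$. Hence $h'\simeq h$.

\subsection{Outer type $A$}

Let $L=M(\sqrt d)$ be a quadratic field extension, with conjugation $z\mapsto\bar z$. Let $A$ be a central simple $L$-algebra with an $L/M$-involution, with class $\alpha$ and index $n$. We have $\cores\alpha=0$. So \eqref{corinj} and Proposition \ref{inner} give
\begin{equation}\label{scalars}
M^\times\subset\Nrd(\alpha).
\end{equation}

Let $\GW_0(A)$ be the subgroup of the Grothendieck--Witt group formed by the differences $[h']-[h]$ of non-degenerate hermitian forms on the same $A$-module. Writing $h'(x,y)=h(ax,y)$ with $a$ self-adjoint, we obtain a homomorphism
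$$\det:\GW_0(A)\longrightarrow M^\times/N_{L/M}\Nrd(\alpha),\qquad[h']-[h]\longmapsto\Nrd(a).$$
This is the refined discriminant of \cite{BP2}. It is invariant under Morita equivalence. Let $N/M$ be a finite extension not containing $L$, and put $A_N=A\otimes_MN$. A non-zero linear form $N\to M$ defines a transfer $\tr:\GW_0(A_N)\to\GW_0(A)$, and $\det\circ\tr=N_{N/M}\circ\det$. There is an extension $N$ of odd degree such that the index of $A_N$ is a power of $2$, as one sees by considering a $2$-Sylow subgroup of the Galois group.

A torsor $\xi$ under $\SU(h)$ is given by a pair $(a,z)$, with $a$ self-adjoint and invertible, $z\in L^\times$ and $\Nrd(a)=z\bar z$ \cite[(29.19)]{KMRT}. We write $w(\xi)\in\GW_0(A)$ for the class defined by $a$. Over $L$ the group becomes inner, and $\xi$ becomes the class of $z$. Since $2r(\xi)=\cores(r(\xi)_N)$ for every quadratic extension $N/M$, we deduce from \eqref{corinj} that
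\begin{equation}\label{twice}
r(\xi)_N=0\iff2r(\xi)=0\iff r(\xi)_L=0\iff z\in\Nrd(\alpha).
\end{equation}

\begin{lem}\label{split}
If $n=1$, then the kernel of $\det$ has order at most $2$, and $r(\xi)=0$ is equivalent to $w(\xi)=0$.
\end{lem}

\begin{proof}
The trace form embeds the kernel of $\det$ in $I^3(M)\simeq\Z/2$. If $r(\xi)=0$, then the invariant $e_3$ of the trace form of $w(\xi)$ vanishes, so $w(\xi)=0$. Conversely, if $w(\xi)=0$ then $\xi$ is trivial, because every element of $L$ of norm $1$ is the determinant of an isometry.
\end{proof}

If $n$ is even, then $(n/2)\alpha$ has order $2$ and trivial corestriction. It is therefore the restriction of a class $Q\in\Br(M)$ of order $2$, which has index $2$ by (D2). A quadratic splitting field $N$ of $Q$ is different from $L$, and $A_N$ has index $n/2$, again by (D2).

\begin{lem}\label{detsurj}
The map $\det$ is surjective.
\end{lem}

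\begin{proof}
The target is killed by $2$, by \eqref{scalars}. Using the transfer from an extension of odd degree, we may assume that $n$ is a power of $2$. The case $n=1$ is clear. If $n>1$, every element of $\Nrd(Q)$ is a norm from a quadratic splitting field of $Q$. By induction and transfer, the image of $\det$ contains the image of $\Nrd(Q)$. The same holds for $Q'=Q+(d,y)$, for any $y\in M^\times$.

By \eqref{corinj}, the non-zero element of $H^3(M,\Z/2)$ dies over $L$. It is thus a multiple of $(d)$, and we can choose $y$ with $(d,y)\neq0$. By (D3) and Proposition \ref{inner}, the groups $\Nrd(Q)$ and $\Nrd(Q')$ are then distinct subgroups of index $2$. They generate $M^\times$.
\end{proof}

\begin{prop}\label{detinj}
If $n>1$ is a power of $2$, then $\det$ is injective.
\end{prop}

\begin{proof}
We use induction on $n$, and assume that $A$ is a division algebra. Let $N=M(\sqrt{d_1})$ split $Q$. Put $d_2=d_1/d$, $N'=M(\sqrt{d_2})$ and $B=NL=N'L$. Both $A_N$ and $A_{N'}$ have index $n/2$. Let $\tr$ be the transfer from $N$ attached to the linear form $1\mapsto0$, $\sqrt{d_1}\mapsto1$. It kills the classes extended from $M$. Let $w$ be in the kernel of $\det$.

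\emph{Step 1: we have $w_{N'}=0$.} For $n>2$ this is the induction hypothesis. For $n=2$, write $w=w(\xi)$ with $\xi=(a,z)$ and $z\in\Nrd(\alpha)$, and apply \eqref{twice} and Lemma \ref{split}.

\emph{Step 2: we have $w=\tr(w_0)$ for some $w_0\in\GW_0(A_N)$.} The argument is that of \cite{BST}. Write $w$ as the difference of an anisotropic form $(V,h)$ and a hyperbolic form. Since $h_{N'}$ is hyperbolic, there are skew-adjoint endomorphisms $f,g$ of $V$ with $(f+\sqrt{d_2}\,g)^2=1$. Thus $f^2+d_2g^2=1$ and $fg=-gf$. The kernel of $g$ is stable under $f$, and $f^2=1$ on it. Eigenvectors of $f$ for the eigenvalues $\pm1$ are isotropic, so $g$ is invertible. The endomorphism
$$\rho=\sqrt d\,(1+f)g^{-1}$$
is self-adjoint, and $\rho^2=d_1$. It makes $V$ an $A_N$-module, and $h$ is the transfer of the hermitian form $h(x,\rho y)+\sqrt{d_1}\,h(x,y)$. A simple $A_N$-module has rank one over $A$, so $V$ has even length over $A_N$. It therefore also carries a hyperbolic form over $A_N$, whose transfer is hyperbolic. Let $w_0$ be the difference of these two forms.

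\emph{Step 3: we may assume that $\det w_0=1$.} Let $x\in N^\times$ represent $\det w_0$. Then $N_{N/M}(x)=z\bar z$ with $z\in\Nrd(\alpha)$. Multiplying $z$ by a suitable $(c/\bar c)^n$, we can arrange that $m=\Tr_{N/M}(x)+\Tr_{L/M}(z)$ is non-zero. The element $y=x+z$ of $B$ satisfies
$$N_{B/N}(y)=mx,\qquad N_{B/L}(y)=mz.$$
By \eqref{scalars} we have $\cores_{B/L}(\alpha_B\cup y)=\alpha\cup mz=0$. Hence $y\in\Nrd(\alpha_B)$, and $\det w_0$ is the class of $m^{-1}$. By Lemma \ref{detsurj}, we can add to $w_0$ a class extended from $M$ with determinant $m$.

If $n>2$, then $w_0=0$ by induction, and we are done. If $n=2$, the kernel of $\det$ on $\GW_0(A_N)$ has order at most $2$. It suffices to find in it a non-zero class extended from $M$. Choose $z_1\in L^\times\setminus\Nrd(\alpha)$. By Lemma \ref{detsurj} there are a form $h$ and an $\SU(h)$-torsor $\xi=(a,z)$ with $z\in z_1\Nrd(\alpha)$. The class $w(\xi)_N$ has trivial determinant, since $\Nrd(\alpha_B)=B^\times$. It is non-zero by \eqref{twice} and Lemma \ref{split}.
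\end{proof}

\begin{proof}[Proof of Theorem \ref{classical} for $G=\SU(h)$]
Let $\xi=(a,z)$ with $r(\xi)=0$. Then $\det w(\xi)=1$ by \eqref{twice}. By Lemma \ref{split} and Proposition \ref{detinj}, the class $w(\xi)$ dies over an extension of odd degree. So $w(\xi)=0$ by the theorem of Bayer-Fluckiger and Lenstra \cite{BL}. Thus $\xi=(1,c/\bar c)$ for some $c\in L^\times$. For such torsors one has
$$r(\xi)=\pm\cores_{L/M}(\alpha\cup c)$$
by \cite[Appendix]{PP}, see also \cite{MPT}. It follows that $c\in\Nrd(\alpha)$. By Merkurjev \cite[Prop.~6.1]{Me}, the reduced norms of the isometries of $h$ are exactly the elements $c/\bar c$ with $c\in\Nrd(\alpha)$. Hence $\xi$ is trivial.

Take $A$ to be a division algebra. Let $\Sigma\subset A^\times$ be generated by the symmetric elements, and let $\Sigma'$ be the group of elements with reduced norm in $M^\times$. Chernousov and Merkurjev \cite{CM} proved that $G(M)/R\simeq\Sigma'/\Sigma$. The group $\Sigma$ contains the commutators \cite[(17.26)]{KMRT}, hence all elements of reduced norm $1$ by Proposition \ref{inner}. Hermitian forms over $A$ are diagonalizable, and $\Nrd(\Sigma)$ contains $N_{L/M}\Nrd(\alpha)$. So $\Nrd(\Sigma)=M^\times$ by Lemma \ref{detsurj}, and $\Sigma=\Sigma'$.
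\end{proof}

\subsection{Types $B$ and $D$}

Let $G$ be the spin group of an algebra with orthogonal involution, with Brauer class $\alpha$. In degree at most $6$ the group is of a type already treated, so we assume that the degree is at least $7$. By (D2) we have $G=\Spin(h)$, where $h$ is a quadratic form, or a skew-hermitian form over a quaternion division algebra $Q$. The \emph{degree} of a subspace is its dimension in the first case, and twice its rank in the second.

In the second case, let $Y$ be the conic of $Q$. Over $M(Y)$, Morita equivalence turns skew-hermitian forms into quadratic forms. A skew-hermitian form which becomes hyperbolic over $M(Y)$ is hyperbolic \cite{De,PSS}.

\begin{lem}\label{isometric}
If $\xi\in H^1(M,G)$ and $r(\xi)=0$, then $\xi$ has trivial image in $H^1(M,\SO(h))$.
\end{lem}

\begin{proof}
We first show that the form $h'$ defined by $\xi$ is isometric to $h$. If $\alpha=0$, then $h'-h$ lies in $I^3(M)$ and its invariant $e_3$ vanishes, which suffices.

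If $\alpha\neq0$, the same argument shows that $h'-h$ gives a class $\psi\in I^4(M(Y))$. At each closed point $P$ of $Y$, the algebra $Q$ splits over the local ring, so a scalar multiple of $\psi$ has good reduction. Hence $e_4(\psi)$ has no residues. With coefficients $E=\Q_2/\Z_2$, consider the localization sequence
$$\bigoplus_PH^2(M(P),E(2))\to H^4(Y,E(3))\to H^4(M(Y),E(3))\to\bigoplus_PH^3(M(P),E(2)).$$
Since $\cd M\le3$, the Hochschild--Serre spectral sequence identifies the second group with $H^2(M,E(2))=K_2(M)\otimes E$, and the first map with the sum of the corestrictions. This map is surjective because its target is divisible. So $e_4(\psi)=0$. As $\cd M(Y)\le4$, we get $\psi=0$, and $h'\simeq h$.

The image of $\xi$ in $H^1(M,\SO(h))$ is therefore trivial, or is the torsor of improper isometries. By Kneser's lemma \cite[(13.38)]{KMRT}, the latter has a point over a field exactly when this field splits $\alpha$. So in the second case $\alpha$ dies over the function field of the torsor $\xi$. Geometrically, this torsor has trivial Picard group and only constant units. Hence $\Br(M)$ injects into the Brauer group of its function field. Thus $\alpha=0$, and the image of $\xi$ is trivial in this case too.
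\end{proof}

\begin{lem}\label{subspace}
There is a non-degenerate subspace $W$ of degree $4$ with non-trivial discriminant.
\end{lem}

\begin{proof}
A non-degenerate quadratic form of dimension at least $2$ over $M$ represents at least two square classes. Otherwise $M$ would be pythagorean. Having finite cohomological dimension, it is not formally real, so it would be quadratically closed, contrary to (D1). If $\alpha=0$, we apply this remark to the complement of a ternary subform.

Suppose that $\alpha\neq0$, and write $h=\langle q_1,q_2,q_3,\dots\rangle$ with pure quaternions $q_i$. The discriminant of $\langle q_i,q_j\rangle$ is $q_i^2q_j^2$. So we may assume that all $q_i^2$ lie in one square class. By the Skolem--Noether theorem,
$$\langle q_1,q_2,q_3\rangle\simeq\langle1,-\lambda,-\mu\rangle\otimes\langle q_1\rangle$$
for some $\lambda,\mu\in M^\times$. Over $M(Y)$, the form $\langle1,-\lambda,-\mu,\lambda\mu\rangle\otimes\langle q_1\rangle$ is similar to the Pfister form with invariant $(\lambda)\cup(\mu)\cup(q_1^2)$. This class lies in $H^3(M,\Z/2)=\alpha\cup M^\times$, so it dies over $M(Y)$. Hence the form of rank $4$ is hyperbolic, and $\langle q_1,q_2,q_3\rangle$ is the sum of a line and a hyperbolic plane. A hyperbolic plane represents all pure quaternions, whose squares fill at least two square classes. The lemma follows.
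\end{proof}

\begin{proof}[Proof of Theorem \ref{classical} for $G=\Spin(h)$]
Let $\GSpin(h)$ be the even Clifford group. It is an extension of $\SO(h)$ by $\mathbb G_m$, hence rational, and there is an exact sequence
$$1\longrightarrow\Spin(h)\longrightarrow\GSpin(h)\stackrel{\nu}{\longrightarrow}\mathbb G_m\longrightarrow1,$$
compatible with passage to non-degenerate subspaces. Let $\partial:M^\times\to H^1(M,G)$ be the boundary map. Take $W$ as in Lemma \ref{subspace}. By \cite[\S15.B]{KMRT}, we have $\Spin(W)=R_{L/M}\SL_1(D)$, where $L/M$ is a quadratic field extension and $D$ is a quaternion $L$-algebra with $\cores[D]=\alpha$. The group $\GSpin(W)(M)$ consists of the elements of $D$ with reduced norm in $M^\times$, and $\nu$ is the reduced norm. So \eqref{corinj} and Proposition \ref{inner} give
\begin{equation}\label{spinnorm}
\nu\bigl(\GSpin(W)(M)\bigr)=\{\lambda\in M^\times:\alpha\cup\lambda=0\}=\Nrd(\alpha).
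\end{equation}

Let $r(\xi)=0$. By Lemma \ref{isometric} and Hilbert's Theorem 90, $\xi=\partial\lambda$ for some $\lambda\in M^\times$. This class comes from $\Spin(W)$. The two geometric factors of $\Spin(W)$ are long root subgroups of $G$, so they have Rost multiplier $1$. The functoriality of the Rost invariant \cite[Part II, \S9]{GMS} gives
$$r(\partial\lambda)=\cores_{L/M}([D]\cup\lambda)=\alpha\cup\lambda.$$
Hence $\xi$ is trivial by \eqref{spinnorm}.

Let $H\subset G(M)$ be the subgroup of $R$-trivial elements. Since $\GSpin(h)$ is rational, $H$ contains the commutator subgroup of $\GSpin(h)(M)$. The group $\GSpin(h)(M)$ is generated by the subgroups $\GSpin(P)(M)$, where $P$ is non-degenerate of degree $2$. Indeed, isometry groups are generated by reflections if $\alpha=0$, and by quasi-reflections in non-degenerate lines otherwise \cite[Ch.~II]{Di}. In the first case one makes the plane of two reflections non-degenerate by inserting the square of a general reflection between them.

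Let $g\in\GSpin(P)(M)$. Then $\nu(g)$ is a norm from the discriminant algebra of $P$, which splits $\alpha$. By \eqref{spinnorm} there is $g'\in\GSpin(W)(M)$ with $\nu(g')=\nu(g)$. Conjugating $g$ does not change its class modulo $H$, and $\GSpin(h)(M)$ is Zariski dense. So we may assume that $W+P$ is non-degenerate of degree $6$. Then $g^{-1}g'$ lies in $\Spin(W+P)(M)$. This group is of type $A_3$, so $g^{-1}g'\in H$.

We have shown that $\GSpin(h)(M)=\GSpin(W)(M)\cdot H$. Hence $G(M)=\SL_1(D)(L)\cdot H$, and this equals $H$ by Proposition \ref{inner}.
\end{proof}

\section{The Hasse principle}\label{sechasse}

We now combine the local results with the patching theorem.

\begin{proof}[Proof of Theorem \ref{main}]
The group $G$ is a product of Weil restrictions of absolutely almost simple groups over finite extensions of $F$. By Shapiro's lemma we may assume that $G$ is absolutely almost simple. Let $Z$ be a torsor with points over all $F_v$. Its Rost invariant vanishes by the injectivity of \eqref{kato}.

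We claim that $Z(F_x)\neq\emptyset$ for all $x\in X$, and go through the list in Section \ref{points}. If $x$ is rigid or of type $2$, this is the hypothesis. If $x$ is of type $3$, it follows from Theorem \ref{local}~b). If $x$ is small, then $\cd F_x\le2$ by Proposition \ref{small}. Over a perfect field of cohomological dimension at most $2$, every torsor under a simply connected group of classical type is trivial. This is due to Merkurjev and Suslin for inner type $A$, and to Bayer-Fluckiger and Parimala for the other types, see \cite{BP}. The claim follows.

By Theorem \ref{local}~b) we also have $G(F_x)/R=1$ at all points of type $3$. Theorem \ref{patch} now gives $Z(F)\neq\emptyset$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{spinor}]
An element $\lambda$ is a spinor norm over a field exactly when the fiber $\nu^{-1}(\lambda)$ in the even Clifford group has a point over that field. This fiber is a torsor under the spin group.
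\end{proof}

\section{The exceptional groups}\label{secexc}

Theorems \ref{patch} and \ref{duality} and Proposition \ref{small} do not depend on the type of $G$. By the argument of Section \ref{sechasse}, the conjecture of \cite{CTPS} therefore holds for any absolutely almost simple, simply connected group $G$ over $F$ with the following properties.
\begin{itemize}
\item At every small point $x$, the set $H^1(F_x,G)$ is trivial. This is an instance of Serre's Conjecture II.
\item At every point $x$ of type $3$, the Rost invariant has trivial kernel on $H^1(F_x,G)$, and $G(F_x)/R=1$.
\end{itemize}
We have verified them only for groups of classical type.

\begin{thebibliography}{99}

\bibitem{BL} E.~Bayer-Fluckiger, H.~W.~Lenstra, \emph{Forms in odd degree extensions and self-dual normal bases}, Amer. J. Math. 112 (1990).

\bibitem{BP} E.~Bayer-Fluckiger, R.~Parimala, \emph{Galois cohomology of the classical groups over fields of cohomological dimension $\le2$}, Invent. Math. 122 (1995).

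\bibitem{BP2} E.~Bayer-Fluckiger, R.~Parimala, \emph{Classical groups and the Hasse principle}, Ann. of Math. 147 (1998).

\bibitem{BST} E.~Bayer-Fluckiger, D.~B.~Shapiro, J.-P.~Tignol, \emph{Hyperbolic involutions}, Math. Z. 214 (1993).

\bibitem{Be} V.~G.~Berkovich, \emph{\'Etale cohomology for non-Archimedean analytic spaces}, Publ. Math. IH\'ES 78 (1993).

\bibitem{BK} S.~Bloch, K.~Kato, \emph{$p$-adic \'etale cohomology}, Publ. Math. IH\'ES 63 (1986).

\bibitem{CM} V.~Chernousov, A.~Merkurjev, \emph{$R$-equivalence and special unitary groups}, J. Algebra 209 (1998).

\bibitem{CHHKPS} J.-L.~Colliot-Th\'el\`ene, D.~Harbater, J.~Hartmann, D.~Krashen, R.~Parimala, V.~Suresh, \emph{Local-global principles for constant reductive groups over semi-global fields}, Michigan Math. J. 72 (2022).

\bibitem{CTPS} J.-L.~Colliot-Th\'el\`ene, R.~Parimala, V.~Suresh, \emph{Patching and local-global principles for homogeneous spaces over function fields of $p$-adic curves}, Comment. Math. Helv. 87 (2012).

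\bibitem{De} I.~Dejaiffe, \emph{Formes antihermitiennes devenant hyperboliques sur un corps de d\'eploiement}, C. R. Acad. Sci. Paris 332 (2001).

\bibitem{Di} J.~Dieudonn\'e, \emph{La g\'eom\'etrie des groupes classiques}, 3rd ed., Springer, 1971.

\bibitem{GMS} S.~Garibaldi, A.~Merkurjev, J.-P.~Serre, \emph{Cohomological invariants in Galois cohomology}, Univ. Lecture Ser. 28, AMS, 2003.

\bibitem{HHK} D.~Harbater, J.~Hartmann, D.~Krashen, \emph{Applications of patching to quadratic forms and central simple algebras}, Invent. Math. 178 (2009).

\bibitem{Hu14} Y.~Hu, \emph{Hasse principle for simply connected groups over function fields of surfaces}, J. Ramanujan Math. Soc. 29 (2014).

\bibitem{Hu19} Y.~Hu, \emph{Reduced norms of division algebras over complete discrete valuation fields of local-global type}, arXiv:1902.06534.

\bibitem{Ka79} K.~Kato, \emph{A generalization of local class field theory by using $K$-groups I}, J. Fac. Sci. Univ. Tokyo 26 (1979).

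\bibitem{Ka86} K.~Kato, \emph{A Hasse principle for two dimensional global fields}, J. reine angew. Math. 366 (1986).

\bibitem{KMRT} M.-A.~Knus, A.~Merkurjev, M.~Rost, J.-P.~Tignol, \emph{The book of involutions}, AMS Colloq. Publ. 44, 1998.

\bibitem{Ku} F.-V.~Kuhlmann, \emph{Elimination of ramification I: the generalized stability theorem}, Trans. Amer. Math. Soc. 362 (2010).

\bibitem{Meh} V.~Mehmeti, \emph{Patching over Berkovich curves and quadratic forms}, Compos. Math. 155 (2019); arXiv:1711.00341.

\bibitem{Me} A.~Merkurjev, \emph{The norm principle for algebraic groups}, St. Petersburg Math. J. 7 (1996).

\bibitem{MPT} A.~Merkurjev, R.~Parimala, J.-P.~Tignol, \emph{Invariants of quasi-trivial tori and the Rost invariant}, St. Petersburg Math. J. 14 (2003).

\bibitem{MS} A.~Merkurjev, A.~Suslin, \emph{$K$-cohomology of Severi--Brauer varieties and the norm residue homomorphism}, Math. USSR Izv. 21 (1983).

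\bibitem{OVV} D.~Orlov, A.~Vishik, V.~Voevodsky, \emph{An exact sequence for $K^M_*/2$ with applications to quadratic forms}, Ann. of Math. 165 (2007).

\bibitem{PP} R.~Parimala, R.~Preeti, \emph{Hasse principle for classical groups over function fields of curves over number fields}, J. Number Theory 101 (2003).

\bibitem{PPS} R.~Parimala, R.~Preeti, V.~Suresh, \emph{Local-global principle for reduced norms over function fields of $p$-adic curves}, Compos. Math. 154 (2018); arXiv:1605.04728.

\bibitem{PSS} R.~Parimala, R.~Sridharan, V.~Suresh, \emph{Hermitian analogue of a theorem of Springer}, J. Algebra 243 (2001).

\bibitem{PS} R.~Parimala, V.~Suresh, \emph{Local-global principle for unitary groups over function fields of $p$-adic curves}, arXiv:2004.10357.

\bibitem{Pr} R.~Preeti, \emph{Classification theorems for hermitian forms, the Rost kernel and Hasse principle over fields with $cd_2(k)\le3$}, J. Algebra 385 (2013).

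\bibitem{Vo} V.~Voevodsky, \emph{On motivic cohomology with $\mathbf Z/l$-coefficients}, Ann. of Math. 174 (2011).

\bibitem{Wa} S.~Wang, \emph{On the commutator group of a simple algebra}, Amer. J. Math. 72 (1950).

\end{thebibliography}

\end{document}
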